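\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Spectral gaps in degree four]{Spectral gaps of left-invariant geometries are detected in degree four}
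\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectral gap $\lambda_1$ of a left-invariant Laplacian on a compact Lie group is a minimum over infinitely many representations. We show that it suffices to look at the fourth tensor power of the adjoint representation. For every compact connected semisimple group of dimension $n$, and every left-invariant Riemannian or sub-Riemannian geometry, this one representation gives $\lambda_1$ up to a factor $C\log n$, where $C$ is an absolute constant. The same holds on all compact simply connected homogeneous manifolds. For simple groups we also bound the mixing time by $Cn(\log n)^2/\lambda_1$, where the power of $n$ is optimal, and the squared diameter by $Cn^3(\log n)^2/\lambda_1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s.intro}

\subsection{A question and the main result}
Let $G$ be a compact connected non-abelian Lie group of dimension $n$, with Lie algebra $\fg$. Any $X_1,\dots,X_m\in\fg$, viewed as left-invariant vector fields, define an operator
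\begin{equation}\label{e.Delta}
\Delta=-(X_1^2+\dots+X_m^2).
\end{equation}
The Laplacians of all left-invariant Riemannian and sub-Riemannian geometries are of this form. For an irreducible unitary representation $\rho$, let $\lambda(\rho)$ be the smallest eigenvalue of $\rho(\Delta)=-\sum\rho(X_i)^2$. By the Peter--Weyl theorem, the spectral gap of $\Delta$ is
\begin{equation}\label{e.PW}
\lambda_1=\inf\{\lambda(\rho):\rho\text{ non-trivial}\}.
\end{equation}

Eldredge, Gordina and Saloff-Coste \cite{EGS} proposed to control the spectrum of $\Delta$ uniformly over all left-invariant metrics. For $\SU(2)$ they found the order of magnitude of $\lambda_1$ as an explicit function of the metric, and Lauret \cite{L1} showed that the infimum in \eqref{e.PW} is then attained in dimension two or three. The question behind these results makes sense for every group. \emph{Given the metric, how large is $\lambda_1$, and where in the spectrum should one look for it?} A satisfactory answer should be uniform in the metric and should remain useful when the dimension of $G$ is large.

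Let $\cF$ be the set of non-trivial irreducible representations that occur in $\Ad^{\otimes4}$, and put
\[
\gamma=\min_{\rho\in\cF}\lambda(\rho).
\]
Equivalently, $\gamma$ is the least Rayleigh quotient of a mean-zero polynomial of degree at most four in the entries of $\Ad_x$. It is an eigenvalue of an explicit symmetric matrix of size $n^4$, and clearly $\lambda_1\le\gamma$. Our main result reverses this inequality.

\begin{theo}\label{t.main}
There is an absolute constant $c>0$ such that, for every $G$, every operator \eqref{e.Delta} and every irreducible representation $\rho$ with $\dim\rho>1$, we have $\lambda(\rho)\ge c\gamma/\log n$. In particular, if $G$ is semisimple, then
\[
\frac{c\,\gamma}{\log n}\le\lambda_1\le\gamma .
\]
\end{theo}

The one-dimensional representations left aside here contribute the spectrum of a constant coefficient operator on the torus $G/[G,G]$, which is explicit. No assumption is made on curvature, on the sizes of the $X_i$, or on the number of brackets needed to span $\fg$. Thanks to this uniformity, the result passes to quotients.

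\begin{cor}\label{c.homog}
Let $M=G/H$ carry a $G$-invariant Riemannian metric, where $G$ is semisimple and $H$ is a proper closed connected subgroup. Let $\gamma(M)$ be the smallest Laplace eigenvalue on the isotypic components of $L^2(M)$ whose type lies in $\cF$. Then
\[
\frac{c\,\gamma(M)}{\log n}\le\lambda_1(M)\le\gamma(M).
\]
Every compact simply connected homogeneous Riemannian manifold of dimension $d\ge2$ has this form, with $n\le d(d+1)/2$.
\end{cor}

Theorem \ref{t.main} follows from a statement whose conclusion does not involve the dimension, and which requires neither reversibility nor homogeneity in time. For a probability measure $\nu$ on $G$, write
\[
\rho(\nu)=\int_G\rho(x)\,d\nu(x),\qquad \theta(\nu)=\max_{\rho\in\cF}\|\rho(\nu)\|,
\]
where $\|\cdot\|$ is the operator norm.

\begin{theo}\label{t.process}
There is an absolute constant $c_0>0$ with the following property. Let $(x_s)_{0\le s\le1}$ be a process in $G$ with continuous paths and independent increments, started at $e$, and let $\nu$ be the law of $x_1$. If $\theta(\nu)\le 1/(10n)$, then
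\[
\|\rho(\nu)\|\le1-c_0\quad\text{for every irreducible $\rho$ with }\dim\rho>1 .
\]
\end{theo}

Two other quantities studied in \cite{EGS} are the diameter and the time needed by the heat kernel to reach equilibrium. Let $\diam$ be the diameter of $G$ for the distance defined by the $X_i$. Let $\tmix$ be the first time at which the diffusion generated by $-\Delta$ is within $1/4$ of Haar measure in total variation.

\begin{theo}\label{t.geom}
There is an absolute constant $C$ such that, if $\fg$ is simple and is generated by $X_1,\dots,X_m$, then
\[
\diam^2\le\frac{Cn^3(\log n)^2}{\lambda_1},\qquad \tmix\le\frac{Cn(\log n)^2}{\lambda_1}.
\]
\end{theo}

In the other direction, $\tmix\ge(\log2)/\lambda_1$, and $\diam^2\ge\pi^2/(4\lambda_1)$ for Riemannian metrics \cite{Li}. So on a simple group the number $\gamma$ determines both quantities up to factors polynomial in $n$. The first bound in Theorem \ref{t.geom} is the eigenvalue inequality conjectured in \cite{EGS}, for simple groups and with a polynomial constant. In Section \ref{s.sub} we show that the power of $n$ in the second bound is optimal, and that the optimal power in the first lies between $2$ and $3$. We do not know whether the logarithm in Theorem \ref{t.main} is necessary.

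\subsection{Volume, or moments}
The route taken in \cite{EGS} goes through a uniform volume doubling property. That property has since been established for quotients of $\SU(2)\times\mathbb R^k$ \cite{EGS2} and for nilpotent groups \cite{BZ,EGS3}, and studied on homogeneous spaces with cyclic brackets \cite{So}. Lauret proved the conjectured bound on $\lambda_1\diam^2$ for several classes of metrics \cite{L2,L3}. These works do not cover all left-invariant metrics on, say, $\SU(3)$. We neither use nor prove doubling. It would compare $\lambda_1$ with the diameter, which is itself hard to compute, and the doubling constant of an $n$-manifold is at least $2^n$.

Theorem \ref{t.main} is closer in spirit to Aldous' conjecture, proved by Caputo, Liggett and Richthammer \cite{CLR}. It says that the gap of any random walk by transpositions on the symmetric group is attained in the standard representation. On Lie groups, exact results of this kind are known for special walks, notably Kac's walk \cite{CCL,Ma}. Alon and Puder \cite{AP} conjecture one for hypergraph walks on unitary groups and prove it in several cases. For random quantum circuits, gap estimates that hold in all representations were obtained by Chen et al.\ \cite{Chen}, and in sharp form by Baer and Haah \cite{BH}, who also discuss the special role of fourth moments. These results are more precise than ours where they apply, and each relies on the structure of its generators. For arbitrary generators we are aware only of qualitative criteria, such as Larsen's alternative \cite{Ka} and the tensor square test of \cite{ZZ}, which use a small tensor power to recognize a proper subalgebra.

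Here is the idea of the proof. Suppose that a unit vector $v$, in a possibly huge representation, is almost fixed by the diffusion until degree four has reached equilibrium. Then the distribution of $v$ among the weight spaces of any maximal torus is close in total variation to a distribution whose low moments we know. A fourth moment inequality for weights shows that no element at a certain critical distance from $e$ can almost fix $v$. The paths of the diffusion are continuous, so they can never cross that distance, and this contradicts equilibrium.

Some ingredients have precedents. Conjugating a special element by a walk that mixes on tuples is a known device for symmetric groups \cite{HSZ}. Haah, Liu and Tan \cite{HLT} used the second moment of the weights to estimate a spectral gap. Formula \eqref{e.okubo} below is a form of Okubo's modified fourth-order index \cite{Ok}.

\section{Preliminaries}\label{s.prelim}

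Throughout, $c$, $C$ and the constants implied by $O(\cdot)$ are absolute. We write $dx$ for the Haar probability measure and $|A|$ for the measure of a set $A$.

\subsection{Representations}
Representations are finite-dimensional and unitary, and $\tau$ is the trace divided by the dimension. For $Z\in\fg$ we put
\[
Z_\rho=-i\rho(Z),\qquad \sigma_\rho(Z)^2=\tau(Z_\rho^2).
\]
Thus $Z_\rho$ is Hermitian and $\rho(\exp Z)=e^{iZ_\rho}$.

Suppose that $\fg$ is simple, that $(E_a)$ is an orthonormal basis for an invariant inner product, and that $\rho$ is irreducible. The Casimir operator $\sum_a(E_a)_\rho^2$ is a scalar $\Omega_\rho$, and
\begin{equation}\label{e.casimir}
\sigma_\rho(Z)^2=\frac{\Omega_\rho|Z|^2}{n},\qquad \|Z_\rho\|^2\le\Omega_\rho|Z|^2,\qquad \Omega_\rho=|\Lambda+w|^2-|w|^2 .
\end{equation}
Here $\Lambda$ is the highest weight and $w$ is half the sum of the positive roots, both identified with elements of a Cartan subalgebra. Weyl's character formula and Harish-Chandra's integral formula \cite{HC} give
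\begin{equation}\label{e.HC}
\tau(e^{iZ_\rho})\int_Ge^{i\langle\Ad_xw,Z\rangle}dx=\int_Ge^{i\langle\Ad_x(\Lambda+w),Z\rangle}dx,\qquad Z\in\fg .
\end{equation}

For general $G$, the next lemma explains how $\theta$ is used.

\begin{lem}\label{l.tensor}
Let $\mu$ be a probability measure on $G$, and let $\fs\subset\fg$ be an ideal with any invariant inner product. For $k\in\{1,2,4\}$, as operators on $\fs^{\otimes k}$,
\[
\Bigl\|\int\Ad_x^{\otimes k}d\mu(x)-\int\Ad_x^{\otimes k}dx\Bigr\|\le\theta(\mu).
\]
\end{lem}

\begin{proof}
It suffices to see that the non-trivial constituents of $\fg_{\mathbb C}^{\otimes k}$ belong to $\cF$. Tensoring with an invariant element embeds $\fg^{\otimes2}$ in $\fg^{\otimes4}$. The non-trivial part $[\fg,\fg]$ of $\fg$ is a quotient of $\fg^{\otimes2}$.
\end{proof}

\subsection{Diffusions and distances}
A process has \emph{independent increments} if $x_s^{-1}x_t$ is independent of $(x_u)_{u\le s}$ whenever $s<t$. The diffusion generated by $-\Delta$ is an example. It solves the Stratonovich equation
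\begin{equation}\label{e.SDE}
dx_t=\sqrt2\,\sum_ix_tX_i\circ dB^i_t,\qquad x_0=e,
\end{equation}
and its law $\nu_t$ satisfies $\rho(\nu_t)=e^{-t\rho(\Delta)}$. In particular $\theta(\nu_t)=e^{-\gamma t}$.

A path with $x^{-1}\dot x=\sum u_iX_i$ is assigned the length $\int|u|$. Minimizing length gives a left-invariant distance $d$, which is finite when the $X_i$ generate $\fg$. Let $B(L)$ be the closed $d$-ball of radius $L$ about $e$. In the generating case we have the Davies--Gaffney estimate \cite{Da,St}: for Borel sets $A,A'$ and $t>0$,
\begin{equation}\label{e.DG}
\langle e^{-t\Delta}1_A,1_{A'}\rangle\le\sqrt{|A|\,|A'|}\;e^{-d(A,A')^2/4t}.
\end{equation}

\section{Fourth moments}\label{s.moments}

In this section $\fg$ is simple.

\begin{defin}
An element $Z\in\fg$ is \textbf{short} if it has the least norm among all $Z'\in\fg$ with $e^{\ad Z'}=e^{\ad Z}$.
\end{defin}

\begin{pro}\label{p.moments}
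There is an absolute constant $C_0\ge1$ such that the following hold for every compact simple $\fg$ and every non-trivial irreducible representation $\rho$ of $\fg$.
\begin{enumerate}
\item[(a)] If $Z$ is short, then $\tau(Z_\rho^4)\le\pi^2\sigma_\rho(Z)^2+C_0\,\sigma_\rho(Z)^4$.
\item[(b)] For all $Z$, $\sigma_{\ad}(Z)^2\le C_0\,\sigma_\rho(Z)^2$.
\item[(c)] For all unit vectors $Y,Z$, $\int\langle\Ad_xY,Z\rangle^4dx\le C_0/n^2$.
\end{enumerate}
\end{pro}

The coefficient $\pi^2$ in (a) matters: we will need it to be smaller than $(2\pi)^2$.

\begin{proof}
For a fixed $\fg$ such a constant exists. Indeed, \eqref{e.casimir} gives $\tau(Z_\rho^4)\le n\sigma_\rho(Z)^4$, the numbers $\Omega_\rho$ are bounded away from zero, and (c) is trivial. So we may assume that $\fg$ is $\mathfrak{su}(N)$, $\mathfrak{so}(N)$ or $\mathfrak{sp}(N/2)$, with defining representation $V=\mathbb C^N$, and that $N$ exceeds a large absolute constant.

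\emph{Step 1: coordinates.}
Use the inner product $-\tr_V(YZ)$. An element $Z$ of the standard Cartan subalgebra is described by the vector $z\in\mathbb R^N$ of eigenvalues of $Z_V$, and this is an isometric embedding. The constraint is $\sum z_a=0$ for $\mathfrak{su}$, and $z_{N+1-a}=-z_a$ in the other two cases. In these coordinates $w_{N+1-a}=-w_a$, and we have the following table, whose last column defines a number $b$.
\[
\begin{array}{c|cccc}
\fg& n& w_a\ (a\le N/2)&\Omega_{\ad}& b\\ \hline
\mathfrak{su}(N)&N^2-1&(N+1-2a)/2&2N&1\\
\mathfrak{so}(N)&N(N-1)/2&(N-2a)/4&N-2&1/2\\
\mathfrak{sp}(N/2)&N(N+1)/2&(N+2-2a)/4&N+2&1/2
\end{array}
\]
In all cases $\Omega_V=n/N$ and
\begin{equation}\label{e.asym}
n=bN^2+O(N),\qquad w_1=\tfrac12bN+O(1),\qquad |w|^2=\tfrac1{12}b^2N^3+O(N^2).
\end{equation}
Put $p_4(Z)=\tr Z_V^4=\sum z_a^4\le|Z|^4$. Since $N>8$, the invariant quartic forms on $\fg$ are spanned by $|Z|^4$ and $p_4(Z)$.

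\emph{Step 2: an exact formula.}
Let $\mathbf Z$ be a standard Gaussian vector in $\fg$, so that $\E|\mathbf Z|^4=n(n+2)$. Expanding $\sum_a[E_a,[E_a,Y]]=-\Omega_{\ad}Y$ gives $\sum_a(E_a)_\rho Y_\rho(E_a)_\rho=(\Omega_\rho-\frac12\Omega_{\ad})Y_\rho$. Hence, by Wick's formula,
\begin{equation}\label{e.wick}
\E\,\tau(\mathbf Z_\rho^4)=3\Omega_\rho^2-\tfrac12\Omega_\rho\Omega_{\ad}.
\end{equation}
Applying this to $V$, we find that $P(Z)=p_4(Z)-\beta|Z|^4$ satisfies $\E P(\mathbf Z)=0$ for
\begin{equation}\label{e.beta}
\beta=\frac{3n/N-\Omega_{\ad}/2}{n+2}=\frac2N+O(N^{-2}).
\end{equation}

The function $m_4(Y,Z)=\int\langle\Ad_xY,Z\rangle^4dx$ is symmetric, and is an invariant quartic form in each variable. It also satisfies $\E\,m_4(Y,\mathbf Z)=3|Y|^4$. These facts force
\begin{equation}\label{e.m4}
m_4(Y,Z)=\frac{3|Y|^4|Z|^4}{n(n+2)}+\kappa P(Y)P(Z)
\end{equation}
for some number $\kappa$ depending only on $\fg$. Now compare the terms of degree four in \eqref{e.HC}. Neither factor on the left has a linear term, and their quadratic terms are multiples of $|Z|^2$. Therefore
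\begin{equation}\label{e.okubo}
\tau(Z_\rho^4)=A_\rho|Z|^4+\kappa D_\rho P(Z),\qquad D_\rho=P(\Lambda+w)-P(w),
\end{equation}
for some number $A_\rho$. Write $\Omega=\Omega_\rho$ and $q=\Omega/n$, so that $\sigma_\rho(Z)^2=q|Z|^2$. By \eqref{e.wick} we have $A_\rho\le3q^2$. Since $\tau(Z_V^4)=p_4(Z)/N$, we also have $\kappa D_V=1/N$.

\emph{Step 3: the size of $D_\rho$.}
The coordinates of $\Lambda$ sum to zero and are non-increasing. (For $\mathfrak{so}(N)$ with $N$ even, we may have to exchange the two middle coordinates. As $w$ vanishes there, this changes neither $\Omega$ nor $D_\rho$.) So $\Lambda$ is a non-negative combination of the vectors
\[
u_j=e_1+\dots+e_j-\tfrac jN(1,\dots,1),\qquad 1\le j<N.
\]
Let $j'=\min(j,N-j)$, and let $w^3$ be the vector with coordinates $w_a^3$. By antisymmetry, $\langle u_j,w\rangle=\sum_{a\le j'}w_a$ and $\langle u_j,w^3\rangle=\sum_{a\le j'}w_a^3$. The numbers $w_1>\dots>w_{j'}\ge0$ form an arithmetic progression, so $\langle u_j,w\rangle\ge j'w_1/2\ge|u_j|w_1/2$. Using $\Omega=|\Lambda|^2+2\langle\Lambda,w\rangle$, we obtain
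\begin{equation}\label{e.Lambda}
|\Lambda|^2\le\Omega,\qquad w_1|\Lambda|\le\Omega,\qquad 0\le\langle\Lambda,w^3\rangle\le w_1^2\langle\Lambda,w\rangle\le\tfrac12w_1^2\Omega .
\end{equation}
All roots have length at least $1/\sqrt2$, so by integrality $|\Lambda|\ge1/(2\sqrt2)$. Thus $\Omega\ge cN$ and $q\ge c/N$. Since $\Omega_{\ad}\le2N$, this proves (b).

By \eqref{e.asym}, \eqref{e.beta}, \eqref{e.Lambda} and $N=O(\Omega)$,
\begin{align*}
p_4(\Lambda+w)-p_4(w)&=4\langle\Lambda,w^3\rangle+O\bigl(N^2|\Lambda|^2+|\Lambda|^4\bigr)=4\langle\Lambda,w^3\rangle+O(\Omega^2),\\
\beta\bigl(|\Lambda+w|^4-|w|^4\bigr)&=\beta\bigl(2|w|^2\Omega+\Omega^2\bigr)=\tfrac13b^2N^2\Omega+O(\Omega^2).
\end{align*}
Subtracting, and using the last part of \eqref{e.Lambda}, we get
\[
-\tfrac13b^2N^2\Omega-C\Omega^2\le D_\rho\le\tfrac16b^2N^2\Omega+C\Omega^2 .
\]
For the representation $V$ we have $\langle\Lambda,w^3\rangle=w_1^3$ and $\Omega=bN+O(1)$, so the same two identities give $D_V=\frac16b^3N^3+O(N^2)$. Hence
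\[
\kappa=\frac{6}{b^3N^4}\bigl(1+O(1/N)\bigr).
\]
As $|P(Z)|\le|Z|^4$, this and \eqref{e.m4} prove (c). Since $1/N=O(q)$, we also obtain
\[
-2q-Cq^2\le\kappa D_\rho\le q+Cq^2 .
\]
Insert this in \eqref{e.okubo}. Using $0\le p_4(Z)\le|Z|^4$ and $0\le\beta\le\min(1,Cq)$, we arrive at
\begin{equation}\label{e.fourth}
\tau(Z_\rho^4)\le q\,p_4(Z)+Cq^2|Z|^4\le\bigl(\max_az_a^2\bigr)\sigma_\rho(Z)^2+C\sigma_\rho(Z)^4 .
\end{equation}

\emph{Step 4: short elements.}
Suppose that $z_a>\pi$ for some $a$. Subtract from $z$ the vector $2\pi(e_a-\frac1N(1,\dots,1))$ for $\mathfrak{su}$, or $2\pi(e_a-e_{N+1-a})$ in the other cases. This does not change $e^{\ad Z}$, and it strictly decreases the norm. The case $z_a<-\pi$ is symmetric. So a short element has $\max|z_a|\le\pi$, and (a) follows from \eqref{e.fourth}.
\end{proof}

\section{Almost invariant vectors}\label{s.barrier}

We return to a general group $G$. Fix an irreducible $\rho$ with $\dim\rho>1$. Let $\fg_1,\dots,\fg_p$ be the simple ideals of $\fg$ on which $\rho$ does not vanish, and let $\fs$ be their sum. The center of $\fg$ acts by scalars. Hence $p\ge1$, and the restriction of $\rho$ to $\fs$ is irreducible. It is a tensor product of non-trivial irreducible representations of the $\fg_j$. Let
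\[
\chi(x)=\tau(\Ad_x|_{\fg_1})\in[-1,1].
\]
This is the normalized character of a member of $\cF$.

\begin{pro}\label{p.barrier}
There is an absolute constant $\varepsilon_0\in(0,1)$ with the following property. Let $v$ be a unit vector in the space of $\rho$, and suppose that some probability measure $\mu$ on $G$ satisfies
\[
\theta(\mu)\le\frac1{100n^2},\qquad\int\|\rho(x)v-v\|^2d\mu(x)\le\varepsilon_0^2 .
\]
Then $\chi\ge1/2$ on the connected component of $e$ in the set
\[
W=\{h\in G:\|\rho(h)v-v\|\le\varepsilon_0\}.
\]
\end{pro}

\begin{proof}
The function $\sigma=\sigma_\rho$ is an invariant Euclidean norm on $\fs$, for which the $\fg_j$ are orthogonal. Define
\[
\ell(h)=\min\{\sigma(Z):Z\in\fs,\ e^{\ad Z}=\Ad_h\text{ on }\fs\}.
\]
This is the distance from the identity to $\Ad_h|_{\fs}$ in the adjoint group of $\fs$, for the bi-invariant metric given by $\sigma$. So $\ell$ is continuous and $\ell(e)=0$. If $Z=\sum Z_j$ attains the minimum, then each $Z_j\in\fg_j$ is short. From $\cos t\ge1-t^2/2$ and Proposition \ref{p.moments}(b) we get $\chi(h)\ge1-C_0\ell(h)^2/2$.

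Let $\eta\le\min(1/100,C_0^{-1/2})$ be a small absolute constant, to be fixed below, and put $\varepsilon_0=\eta^2$. By the intermediate value theorem, it suffices to show that no $h\in W$ has $\ell(h)=\eta$. Suppose that $h$ is such an element, and let $Z$ attain the minimum. Then $\rho(h)e^{-iZ_\rho}$ commutes with $\rho(\fs)$, so by Schur's lemma
\[
\rho(h)=e^{i(Z_\rho-\phi)}\quad\text{for some }\phi\in[-\pi,\pi].
\]
Let $\xi$ be a real random variable whose law is defined by
\[
\E f(\xi)=\int\langle f(Z_\rho)\rho(x)v,\rho(x)v\rangle\,d\mu(x).
\]

\emph{The moments of $\xi$.}
Consider the linear form on $\fs^{\otimes k}$ given by
\[
T(Y_1\otimes\dots\otimes Y_k)=\langle(Y_1)_\rho\cdots(Y_k)_\rho v,v\rangle .
\]
For a $\sigma$-orthonormal basis $(E_a)$ of $\fs$, the operator $\sum(E_a)_\rho^2$ is a scalar. Taking traces shows that this scalar is $\dim\fs\le n$. Hence
\[
\|T\|^2\le\sum_{a_1,\dots,a_k}\|(E_{a_1})_\rho\cdots(E_{a_k})_\rho v\|^2\le n^k .
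\]
We have $\E\xi^k=\int T\bigl((\Ad_x^{-1}Z)^{\otimes k}\bigr)d\mu(x)$. With Haar measure in place of $\mu$, this integral equals $\tau(Z_\rho^k)$ by Schur's lemma. Lemma \ref{l.tensor}, after taking adjoints, therefore gives
\[
|\E\xi^k-\tau(Z_\rho^k)|\le\theta(\mu)\,n^{k/2}\eta^k\le\eta^k/100,\qquad k=1,2,4 .
\]
With respect to $\tau$, the operators $(Z_j)_\rho$ are independent centered random variables. So $\tau(Z_\rho)=0$, $\tau(Z_\rho^2)=\eta^2$, and by Proposition \ref{p.moments}(a)
\[
\tau(Z_\rho^4)\le\sum_j\tau\bigl((Z_j)_\rho^4\bigr)+3\eta^4\le\pi^2\eta^2+(C_0+3)\eta^4 .
\]
Writing $\|\cdot\|_k$ for the $L^k$ norm of a random variable, we conclude that
\begin{equation}\label{e.xi}
\begin{gathered}
0.99\eta\le\|\xi-\E\xi\|_2\le\|\xi\|_2\le1.01\eta,\\
\|\xi\|_4\le(\pi\eta)^{1/2}+(C_0+4)^{1/4}\eta .
\end{gathered}
\end{equation}

\emph{The variable $\xi$ is close to a lattice.}
Since $h\in W$, we have $\|\rho(h)\rho(x)v-\rho(x)v\|\le\varepsilon_0+2\|\rho(x)v-v\|$ for every $x$. Taking the $L^2(\mu)$ norm gives $\|e^{i(\xi-\phi)}-1\|_2\le3\varepsilon_0$. Write
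\[
\xi-\phi=2\pi K+R,\qquad K\in\mathbb Z,\quad|R|\le\pi .
\]
As $|e^{iR}-1|\ge2|R|/\pi$, we get $\|R\|_2\le5\eta^2$, and then $\|R\|_4\le(\pi\|R\|_2)^{1/2}\le4\eta$. Moreover $|\phi|\le|\phi+2\pi K|=|\xi-R|$, so $|\phi|\le\|\xi\|_2+\|R\|_2\le2\eta$. Now \eqref{e.xi} yields
\begin{align*}
\|2\pi K\|_2&\ge\|\xi-\E\xi\|_2-\|R\|_2\ge0.9\eta,\\
\|2\pi K\|_4&\le\|\xi\|_4+|\phi|+\|R\|_4\le(\pi\eta)^{1/2}+\bigl((C_0+4)^{1/4}+6\bigr)\eta .
\end{align*}
But $K$ is an integer, so $K^4\ge K^2$, and therefore
\[
\|2\pi K\|_4\ge\bigl(2\pi\|2\pi K\|_2\bigr)^{1/2}\ge(1.8\,\pi\eta)^{1/2}.
\]
The two bounds on $\|2\pi K\|_4$ are incompatible once $\eta$ is small enough in terms of $C_0$.
\end{proof}

\section{Combining the estimates}\label{s.combining}

\begin{proof}[Proof of Theorem \ref{t.process}]
Put $c_0=\varepsilon_0^2/160$, and suppose that $\|\rho(\nu)\|=1-\delta$ with $\delta<c_0$. Choose unit vectors $u,v$ with $\langle\rho(\nu)u,v\rangle=1-\delta$. The vectors $u_s=\E\,\rho(x_s^{-1}x_1)u$ are deterministic, depend continuously on $s$, and have norm at most $1$. By independence of the increments,
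\[
M_s=1-\operatorname{Re}\langle\rho(x_s)u_s,v\rangle
\]
is the conditional expectation of $1-\operatorname{Re}\langle\rho(x_1)u,v\rangle$ given the path up to time $s$. It is thus a continuous non-negative martingale with mean $\delta$. Also $\|\rho(x_s)^{-1}v-u_s\|^2\le2M_s$. By Doob's maximal inequality, with probability at least $1-8\delta/\varepsilon_0^2\ge19/20$,
\begin{equation}\label{e.tube}
\|\rho(x_s)^{-1}v-u_s\|\le\varepsilon_0/2\quad\text{for all }s\in[0,1].
\end{equation}

Let $(x_s')$ be an independent copy of the process, put $y_s=x_s'x_s^{-1}$, and let $\mu$ be the law of $y_1$. For every representation $\rho'$ we have $\rho'(\mu)=\rho'(\nu)\rho'(\nu)^*$. Hence $\theta(\mu)\le1/(100n^2)$ and
\[
\int\|\rho(y)v-v\|^2d\mu(y)=2-2\|\rho(\nu)^*v\|^2\le4\delta\le\varepsilon_0^2 .
\]
So Proposition \ref{p.barrier} applies to $v$. With probability at least $9/10$, both copies satisfy \eqref{e.tube}. In that case
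\[
\|\rho(y_s)v-v\|=\|\rho(x_s)^{-1}v-\rho(x_s')^{-1}v\|\le\varepsilon_0\quad\text{for all }s .
\]
Then $(y_s)$ is a continuous path in $W$ starting at $e$, and so $\chi(y_1)\ge1/2$. It follows that $\E\chi(y_1)\ge\frac9{20}-\frac1{10}>\frac13$. On the other hand $\E\chi(y_1)\le\theta(\mu)\le\frac1{100}$, because $\chi$ is the normalized character of a member of $\cF$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
We may assume that $\gamma>0$. Run the diffusion \eqref{e.SDE} up to time $t=\log(10n)/\gamma$, so that $\theta(\nu_t)=1/(10n)$. Theorem \ref{t.process} gives $e^{-t\lambda(\rho)}\le1-c_0$, and hence $\lambda(\rho)\ge c_0\gamma/\log(10n)$. If $G$ is semisimple, every non-trivial irreducible representation has dimension greater than one.
\end{proof}

\section{Diameter and mixing time}\label{s.geom}

Here we prove Theorem \ref{t.geom}. So $\fg$ is simple and is generated by the $X_i$, and in particular $\lambda_1>0$.

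\subsection{Good bases}
We use the norm $|X|^2=-\tr(\ad X)^2$, for which $\|\ad X\|\le|X|$. Let $d_0$ be the corresponding bi-invariant distance, and let $U_\varepsilon$ be its open ball of radius $\varepsilon$ about $e$. Note that $\|\Ad_x-\Ad_y\|\le d_0(x,y)$. This metric has Ricci curvature $1/4$, so its diameter is at most $2\pi\sqrt n$ by Myers' theorem. By the Bishop--Gromov theorem, for $0<\varepsilon\le1$,
\begin{equation}\label{e.vol}
|U_\varepsilon|\ge\Bigl(\frac{\varepsilon}{2\pi\sqrt n}\Bigr)^n,\qquad\operatorname{vol}_0(G)\le(4\pi\sqrt n)^n,
\end{equation}
where $\operatorname{vol}_0$ is the Riemannian volume.

Both $\Delta$ and $d$ depend only on $\sum X_i\otimes X_i$. So we may assume that $m\le n$ and that $a=|X_1|$ is the largest of the $|X_i|$. The adjoint representation shows that $\lambda_1\le\frac1n\sum|X_i|^2\le a^2$. Set
\[
Y=X_1/a,\qquad T=\log(4n^2)/\lambda_1 .
\]
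Then $\theta(\nu_T)\le1/(4n^2)$. For every unit vector $u\in\fg$ we have $\int\langle u,\Ad_xY\rangle^2dx=1/n$. Lemma \ref{l.tensor} and Proposition \ref{p.moments}(c) therefore give
\begin{equation}\label{e.PZ}
\E\langle u,\Ad_{x_T}Y\rangle^2\ge\frac3{4n},\qquad\E\langle u,\Ad_{x_T}Y\rangle^4\le\frac{C_0+1}{n^2}.
\end{equation}

Call unit vectors $Y_1,\dots,Y_n\in\fg$ a \textbf{good basis} if $|\sum t_jY_j|\ge|t|/(4n)$ for all $t\in\mathbb R^n$.

\begin{lem}\label{l.basis}
Let $S\subset\fg$ be a compact set of unit vectors. If $\max_{y\in S}|\langle u,y\rangle|\ge1/(4\sqrt n)$ for every unit vector $u$, then $S$ contains a good basis.
\end{lem}

\begin{proof}
Choose $Y_1,\dots,Y_n\in S$ that maximize $|\det(Y_1,\dots,Y_n)|$. By Cramer's rule, every element of $S$ has coordinates in $[-1,1]$ in this basis. So for every unit vector $u$,
\[
\frac1{4\sqrt n}\le\sum_j|\langle u,Y_j\rangle|\le\sqrt n\Bigl(\sum_j\langle u,Y_j\rangle^2\Bigr)^{1/2}.
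\]
The claim follows, since a square matrix and its transpose have the same singular values.
\end{proof}

\begin{lem}\label{l.inverse}
There is an absolute constant $c_1\in(0,1/2)$ such that the following holds with $r=c_1n^{-3}$. Let $(Y_j)$ be a good basis, let $0<s\le r$, and let $F:[-s,s]^n\to G$ be a $C^1$ map with
\[
|(\partial_jF)F^{-1}-Y_j|\le nr\quad\text{for all }j .
\]
Then $F$ is injective, its Jacobian with respect to $\operatorname{vol}_0$ is at least $(8n)^{-n}$, and its image contains $U_{s/8n}F(0)$.
\end{lem}

\begin{proof}
After a right translation we may assume that $F(0)=e$, so that $d_0(e,F)\le2nr<1$. The exponential map is a diffeomorphism from $\{|X|<\pi\}$ onto $U_\pi$. Thus $f=\log F$ is well defined, $|f|\le2nr$, and
\[
(\partial_jF)F^{-1}=\frac{e^{\ad f}-1}{\ad f}\,\partial_jf .
\]
It follows that $|\partial_jf-Y_j|\le Cnr$. Consider the matrix with columns $\partial_jf$ and the matrix with columns $(\partial_jF)F^{-1}$. In operator norm, each is within $Cn^{3/2}r$ of the matrix with columns $Y_j$, and this is at most $1/(8n)$ if $c_1$ is small. The Jacobian bound follows, and so does the inequality $|f(t)-f(t')|\ge|t-t'|/(8n)$. Finally, $f$ is open on the interior of the cube and $|f|\ge s/(8n)$ on its boundary. So its image contains the open ball of that radius.
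\end{proof}

\subsection{The diameter}
We first replace the diffusion by paths of controlled length.

\begin{lem}\label{l.short}
For $t,L>0$ and $0<\varepsilon\le1$,
\[
\Prob\bigl(d_0(x_t,B(L))\ge2\varepsilon\bigr)\le|U_\varepsilon|^{-1/2}e^{-L^2/4t}.
\]
\end{lem}

\begin{proof}
Let $u$ be uniformly distributed in $U_\varepsilon$ and independent of $x_t$. By \eqref{e.DG}, the right side bounds the probability that $d(U_\varepsilon,ux_t)\ge L$. Outside this event we can write $ux_t=u'h$ with $u'\in U_\varepsilon$ and $h\in B(L)$, and then $d_0(x_t,h)<2\varepsilon$.
\end{proof}

\begin{proof}[Proof of the diameter bound in Theorem \ref{t.geom}]
Let $\varepsilon=r/(8n)$. By \eqref{e.vol}, $\log(2/|U_\varepsilon|)\le Cn\log n$. We can therefore choose
\[
L\le C\sqrt{Tn\log n}\le C\sqrt n\,(\log n)/\sqrt{\lambda_1}
\]
so that the probability in Lemma \ref{l.short} is at most $1/(4n)$ at time $T$. Let $u$ be a unit vector. By \eqref{e.PZ}, some $x$ with $d_0(x,B(L))<2\varepsilon$ satisfies $\langle u,\Ad_xY\rangle^2\ge1/(2n)$. So some $h\in B(L)$ satisfies
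\[
|\langle u,\Ad_hY\rangle|\ge(2n)^{-1/2}-2\varepsilon\ge1/(4\sqrt n).
\]
By Lemma \ref{l.basis}, there is a good basis $Y_j=\Ad_{h_j}Y$ with $h_j\in B(L)$. The map
\[
F(t)=\prod_{j=1}^n\exp(t_jY_j)=\prod_{j=1}^nh_j\exp(t_jX_1/a)h_j^{-1},\qquad t\in[-r,r]^n,
\]
satisfies the hypothesis of Lemma \ref{l.inverse}. Hence $U_\varepsilon\subset B(R)$, where
\[
R=n(2L+r/a)\le Cn^{3/2}(\log n)/\sqrt{\lambda_1}.
\]

We finish with a concentration argument in the style of \cite{GM}. Let $y\in G$ and $t=\log(2/|U_\varepsilon|)/\lambda_1$. The spectral gap and \eqref{e.DG} give
\[
\tfrac12|U_\varepsilon|^2=|U_\varepsilon|^2-e^{-\lambda_1t}|U_\varepsilon|\le\langle e^{-t\Delta}1_{U_\varepsilon},1_{yU_\varepsilon}\rangle\le|U_\varepsilon|\,e^{-d(U_\varepsilon,yU_\varepsilon)^2/4t}.
\]
Thus $d(U_\varepsilon,yU_\varepsilon)\le2\log(2/|U_\varepsilon|)/\sqrt{\lambda_1}$, and $d(e,y)\le2R+Cn(\log n)/\sqrt{\lambda_1}$.
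\end{proof}

\subsection{The mixing time}
We perturb the driving noise, as in Bismut's approach to hypoellipticity \cite{Bi}.

\begin{proof}[Proof of the mixing bound in Theorem \ref{t.geom}]
Let $Y_j=\Ad_{x_{jT}}Y$ for $1\le j\le M$, where $M$ is chosen below. Fix a unit vector $u$. By \eqref{e.PZ} and the Paley--Zygmund inequality, given the path up to time $(j-1)T$, the event $|\langle u,Y_j\rangle|\ge1/(2\sqrt n)$ has probability at least $1/(4C_0+4)$. The unit sphere has a $1/(4\sqrt n)$-net of size at most $(1+8\sqrt n)^n$. Take $M=\lceil Cn\log n\rceil$ with $C$ large. By a union bound and Lemma \ref{l.basis}, with probability at least $0.95$ the set $\{Y_1,\dots,Y_M\}$ contains a good basis.

Define
\[
b=\frac r{100M},\qquad s=\frac b{100M},\qquad\delta=\frac{b^2}{2a^2}\le T,\qquad I_j=[jT,jT+\delta].
\]
We have $\E|\Ad_{x_t}Y-Y|^2\le2t\sum_i|[X_i,Y]|^2\le2tna^2$. So the random variables
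\[
\epsilon_j=\frac1\delta\int_{I_j}|\Ad_{x_t}Y-Y_j|\,dt
\]
satisfy $\E\epsilon_j\le b\sqrt n$. Let $\mathcal E$ be the event that $\{Y_1,\dots,Y_M\}$ contains a good basis and that $\epsilon_j\le nr/2$ for all $j$. By Markov's inequality, $\Prob(\mathcal E)\ge0.9$.

For $y\in[-s,s]^M$, add to $B^1$ the function whose derivative is $y_j/(\sqrt2a\delta)$ on $I_j$ and zero elsewhere. Its Cameron--Martin norm is $|y|/b\le1/100$. By Pinsker's inequality, this shift changes the law of the noise by at most $0.01$ in total variation. The solution of \eqref{e.SDE} for the shifted noise is $k_tx_t$, where
\[
k_0=e,\qquad k_t^{-1}\dot k_t=\sum_j\frac{y_j}\delta1_{I_j}(t)\Ad_{x_t}Y .
\]
Put $t_0=(M+1)T$ and $F(y)=k_{t_0}$. Differentiating this ordinary differential equation with respect to $y_j$ gives
\[
(\partial_jF)F^{-1}=\frac1\delta\int_{I_j}\Ad_{k_t}\Ad_{x_t}Y\,dt .
\]
Since $d_0(e,k_t)\le Ms\le nr/2$, on $\mathcal E$ this vector is within $nr$ of $Y_j$, for every $y$.

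Now let $y$ be uniformly distributed in $[-s,s]^M$ and independent of the noise. Condition on a path in $\mathcal E$, and on the $M-n$ coordinates of $y$ outside the lexicographically first index set of a good basis. By Lemma \ref{l.inverse} and \eqref{e.vol}, the conditional law of $F(y)x_{t_0}$ has a density with respect to Haar measure that is at most
\[
\operatorname{vol}_0(G)\,(8n)^n(2s)^{-n}\le e^{Cn\log n}.
\]
Consequently $\nu_{t_0}$ is within $0.11$, in total variation, of a probability measure with density $f\le e^{Cn\log n}$. Finally $\|e^{-t\Delta}f-1\|_2\le e^{-\lambda_1t}\|f\|_2\le0.1$ for some $t\le Cn(\log n)/\lambda_1$. Therefore $\tmix\le t_0+t\le Cn(\log n)^2/\lambda_1$.
\end{proof}

\section{Consequences of the main theorem}\label{s.consequences}

\subsection{Homogeneous spaces}
\begin{proof}[Proof of Corollary \ref{c.homog}]
Identify the tangent space at the base point with an $\Ad(H)$-invariant complement of the Lie algebra $\mathfrak h$ of $H$. Let $(X_i)$ be an orthonormal basis of this complement for the given metric. The operator $\Delta=-\sum X_i^2$ commutes with right translations by $H$. Comparing Dirichlet forms shows that it agrees with the Laplacian of $M$ on right $H$-invariant functions. So the eigenvalues of type $\rho$ on $M$ are those of $\rho(\Delta)$ on the $H$-fixed vectors of $\rho$, up to replacing $\rho$ by its dual, which preserves $\cF$.

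Let $\Delta'$ be minus the sum of the squares of a basis of $\mathfrak h$. Since $H$ is connected, the kernel of $\rho(\Delta')$ is exactly the space of $H$-fixed vectors. As $t\to\infty$, the smallest eigenvalue of $\rho(\Delta+t\Delta')$ therefore tends to the smallest eigenvalue of $\rho(\Delta)$ on this space, or to $\infty$ if the space is zero. Apply Theorem \ref{t.main} to $\Delta+t\Delta'$ and let $t\to\infty$, using that $\cF$ is finite. This gives the lower bound, and the upper bound is trivial.

If $M$ is simply connected, let $G$ be the commutator subgroup of the identity component of its isometry group. Then $M/G$ is a torus, over which $M$ fibers with connected fibers, so it is a point. Thus $G$ is transitive. The isotropy group is connected because $M$ is simply connected, and $\dim G\le d(d+1)/2$.
\end{proof}

\subsection{Diffusions with drift}
Let $X_0\in\fg$ and $\mathcal L=X_0-\Delta$. This operator need not be symmetric, and the drift may be needed to generate $\fg$.

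\begin{cor}
Suppose that $\|e^{t_0\rho(\mathcal L)}\|\le1/2$ for all $\rho\in\cF$. Then $\|e^{t\rho(\mathcal L)}\|\le1/2$ for all $t\ge Ct_0\log n$ and all irreducible $\rho$ with $\dim\rho>1$.
\end{cor}

\begin{proof}
Apply Theorem \ref{t.process} to the diffusion generated by $\mathcal L$, run up to time $t_0\lceil\log_2(10n)\rceil$. Then use the semigroup property $\lceil1/c_0\rceil$ times.
\end{proof}

\subsection{Walks along connected subgroups}
Let $H_1,\dots,H_k$ be closed connected subgroups of $G$, with Haar probability measures $\mu_j$, and let $\omega_j\ge0$. Consider the walk that is multiplied by a uniform element of $H_j$ at rate $\omega_j$. In a representation $\rho$, its generator is $-\rho(\mathcal D)$, where
\[
\rho(\mathcal D)=\sum_j\omega_j\bigl(I-\rho(\mu_j)\bigr).
\]
This class contains Kac's walk on any weighted graph, the hypergraph walks of \cite{AP}, and continuous-time random circuits with Haar-distributed gates.

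\begin{cor}
Theorem \ref{t.main} holds with $\mathcal D$ in place of $\Delta$, for every choice of subgroups and rates.
\end{cor}

\begin{proof}
Let $j_1,\dots,j_l$ be the indices used up to time $t$, and consider the random measure $\nu=\mu_{j_1}*\dots*\mu_{j_l}$. Then $\E\rho(\nu)=e^{-t\rho(\mathcal D)}$. Let $\rho\in\cF$ and $u_t=\rho(\nu)^*u$. The operators $\rho(\mu_j)$ are orthogonal projections, so
\[
\frac d{dt}\E\|u_t\|^2=-\E\langle\rho(\mathcal D)u_t,u_t\rangle\le-\gamma\,\E\|u_t\|^2 .
\]
Summing over orthonormal bases and over $\cF$ gives $\E\,\theta(\nu)^2\le n^4e^{-\gamma t}$. Assume $\gamma>0$ and take $t=\log(200n^6)/\gamma$. Then $\theta(\nu)<1/(10n)$ with probability at least $1/2$.

Running Brownian motions on $H_{j_1},\dots,H_{j_l}$ in succession, each for a long time, exhibits $\nu$ as a weak limit of laws of the kind considered in Theorem \ref{t.process}. So $\theta(\nu)<1/(10n)$ implies $\|\rho(\nu)\|\le1-c_0$ for every irreducible $\rho$ with $\dim\rho>1$. Taking expectations, we get $e^{-t\lambda(\rho)}\le1-c_0/2$.
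\end{proof}

\begin{rem}
Continuity of paths and connectedness of subgroups cannot be dropped. For $\SO(3)$, the set $\cF$ consists of the spherical harmonics of degrees $1$ to $4$. The icosahedral group fixes no non-zero vector in these, but it fixes one in degree $6$.
\end{rem}

\section{Sub-Riemannian examples}\label{s.sub}

Geometries of bounded rank on large groups show that the powers of $n$ in Theorem \ref{t.geom} cannot be removed. We use a result of Anshu, Balasubramanian, Haferkamp, Harrow and Tan \cite{ABHHT}, which builds on \cite{BH}. There are absolute constants $k$ and $c_2>0$ such that, for every large power of two $N$, some set $S\subset\PU(N)$ with at most $k$ elements satisfies
\begin{equation}\label{e.expander}
\sum_{s\in S}\|\rho(s)v-v\|^2\ge c_2\|v\|^2
\end{equation}
for all non-trivial irreducible $\rho$ and all $v$.

\begin{pro}
As $N\to\infty$ through powers of two, there are left-invariant sub-Riemannian geometries of bounded rank on $\PU(N)$ with
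\[
\lambda_1\ge c_2,\qquad\diam\ge n^{1-o(1)},\qquad\tmix\ge n^{1-o(1)}.
\]
There are also left-invariant Riemannian metrics satisfying these three bounds.
\end{pro}

\begin{proof}
Write each $s\in S$ as the image of $\exp X_s$, where $X_s\in\mathfrak{su}(N)$ has operator norm at most $2\pi$, and let $\Delta=-\sum X_s^2$. Since $\|\rho(s)v-v\|\le\|\rho(X_s)v\|$, \eqref{e.expander} gives $\lambda_1\ge c_2$. The subalgebra generated by the $X_s$ is normalized by a dense subgroup. It is therefore an ideal, and so it is all of $\mathfrak{su}(N)$.

Fix $\alpha\in(0,1/2)$ and put $L=\lceil n^{1-\alpha}\rceil$. Lift paths to $\SU(N)$. By Picard iteration, the endpoint of a path of length at most $1$ is a series
\[
\sum_{j\ge0}\ \sum_{s_1,\dots,s_j\in S}I_{s_1\dots s_j}X_{s_1}\cdots X_{s_j},\qquad|I_{s_1\dots s_j}|\le1/j!\,.
\]
Truncating at a level $J=O(\log L/\log\log L)$ causes an error at most $L^{-2}$ in operator norm, and leaves $L^{o(1)}$ real coefficients. Rounding these to multiples of $L^{-2}$ causes an error $L^{-2+o(1)}$. So these endpoints are covered by $\exp(L^{o(1)})$ sets of diameter at most $1/(100L)$ in operator norm. Multiplying $L$ of them, we see that
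\[
A=\{x\in\PU(N):d_0(x,B(L))<1/100\}
\]
is covered by the images of $\exp(L^{1+o(1)})=e^{o(n)}$ subsets of $\SU(N)$, each of diameter at most $1/10$ in operator norm. If $u_0$ lies in one such subset, then $|\tr(u_0^{-1}u)|\ge0.9N$ on its image. By concentration of measure on $\SU(N)$ \cite{GM}, this event has probability at most $Ce^{-cN^2}$. Hence $|A|=o(1)$, and in particular $\diam>L$.

By Lemma \ref{l.short} and \eqref{e.vol}, $\Prob(x_t\in A)=1-o(1)$ at time $t=cL^2/(n\log n)$. Thus $\tmix\ge cn^{1-2\alpha}/\log n$ for large $N$. Since $\alpha$ is arbitrary, the first claim follows.

Finally, fix $N$ and add to $\Delta$ the bi-invariant Laplacian multiplied by a small $\kappa>0$. This does not decrease $\lambda_1$. A path of length $L$ for the resulting Riemannian metric ends within $d_0$-distance $\sqrt\kappa L$ of $B(L)$, and so it ends in $A$. As $\kappa\to0$, the law of the new diffusion at time $t$ converges weakly to $\nu_t$, and $A$ is open. So both lower bounds persist for small $\kappa$.
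\end{proof}

\begin{rem}
The adjoint representation alone does not control the gap. If $N\ge3$ and the $X_i$ span $\mathfrak{so}(N)\subset\mathfrak{su}(N)$, then $\lambda_1=0$ although $\lambda(\Ad)>0$. We do not know whether $\Ad^{\otimes2}$ can replace $\Ad^{\otimes4}$ in Theorem \ref{t.main}.
\end{rem}

\end{document}
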